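# Dimension-free tail bounds for degenerate $U$-statistics and Gaussian chaos

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines the size of the deviations of a degenerate $U$-statistic in high dimensions. For sample means, Talagrand's inequality bounds the error at any confidence level by its expectation, a weak variance and an envelope term, with no further dependence on the dimension. We prove the corresponding inequality for canonical $U$-statistics of every order with values in any separable Banach space. The bound is two-sided apart from its envelope term, and its constants depend only on the order. In the Gaussian limit the envelope term disappears, which proves the conjecture of Adamczak, Latała and Meller on the moments of vector-valued Gaussian chaos. As an application, we find the order of the upper quantiles of the max-norm error of a randomized incomplete $U$-statistic, for every order of degeneracy and every computational budget. The proof splits the sample at random, selects a direction from one half and evaluates it on the other. It also gives a short proof of Latała's theorem on real-valued chaos.

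## 1. Introduction

Let $X_1,\dots,X_n$ be i.i.d. with distribution $P$ on a measurable space $S$. Let $h:S^r\to\mathbb R^d$ be a symmetric kernel with mean $\theta=P^rh$. The complete $U$-statistic $U_n(h)$ averages $h(X_\iota)$ over all $r$-subsets $\iota$ of $\{1,\dots,n\}$. Its randomized incomplete version with budget $N$ is
$$U'_{n,N}=\frac1N\sum_{l=1}^N h(X_{\iota_l}),\tag{1.1}$$
where $\iota_1,\dots,\iota_N$ are independent uniformly chosen $r$-subsets, independent of the data. Simultaneous inference on $\theta$ rests on the upper quantiles of $|U'_{n,N}-\theta|_\infty$.

Chen and Kato [9] showed that these quantiles have Gaussian approximations when $d\gg n$ in two cases. Either $h$ is non-degenerate, or $h$ is degenerate of order $k-1$ and $N\ll n^k$ up to logarithmic factors. In the second case the error is of order $N^{-1/2}$, whereas the complete statistic attains $n^{-k/2}$. Reaching that accuracy takes $N\gtrsim n^k$, and the error is then governed by a high-dimensional Gaussian chaos of order $k$. This regime was left open in [9]. Its most basic question is how large the error is at confidence level $1-e^{-p}$.

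For a sample mean $\bar X$ of vectors bounded by $b$, Talagrand's inequality [18] gives the answer:
$$\big(\mathbb E|\bar X-\mathbb E\bar X|_\infty^p\big)^{1/p}\lesssim \mathbb E|\bar X-\mathbb E\bar X|_\infty+\sigma\sqrt{p/n}+bp/n,\tag{1.2}$$
where $\sigma^2$ is the largest coordinate variance. The dimension and the correlations enter only through the first term, which does not depend on $p$. The parameter $\sigma$ is *weak*, meaning that the supremum over directions stands outside the expectation.

For degenerate $U$-statistics of order two or more, the known dimension-free bounds for general norms are either not sharp or contain *strong* parameters, that is, expected suprema over additional directions. These are about as hard to evaluate as the tail itself. The difficulty persists in the Gaussian limit. Let $G=\sum_{i,j}a_{ij}g_ig'_j$ have coefficients in a normed space, where $g,g'$ are independent standard Gaussian vectors. Adamczak, Latała and Meller [3, 4] conjectured that
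$$\begin{aligned}\big(\mathbb E|G|^p\big)^{1/p}\asymp{}&\ \mathbb E|G|+\sqrt p\sup_{|x|_2\le1}\Big(\mathbb E\Big|\sum a_{ij}x_ig_j\Big|+\mathbb E\Big|\sum a_{ij}g_ix_j\Big|\Big)\\&+\sqrt p\sup_{|(x_{ij})|_2\le1}\Big|\sum a_{ij}x_{ij}\Big|+p\sup_{|x|_2,|y|_2\le1}\Big|\sum a_{ij}x_iy_j\Big|,\end{aligned}\tag{1.3}$$
and that an analogous formula holds in every order. To our knowledge this has remained open even in order two.

The goal of this paper is to extend (1.2) to all orders. Our first contribution, Theorem 3.1, is a moment inequality for canonical $U$-statistics in which the strong parameters are replaced by weak ones, together with a matching lower bound. It requires no condition on the norm, the dimension or the spectrum of the kernel. Our second contribution, Theorem 3.2, is the conjectured formula for Gaussian chaos of every order. Our third, Theorem 4.2 and Corollary 4.3, is a single formula for the order of the upper quantiles of $|U'_{n,N}-\theta|_\infty$. It covers $N\ll n^k$, $N\asymp n^k$ and $N\gg n^k$ alike.

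### 1.1. Existing literature

For real-valued kernels, moment inequalities with weak parameters are due to Giné, Latała and Zinn [11] in order two and to Adamczak [1] in all orders. The latter rest on Latała's two-sided estimate for real Gaussian chaos [14], whose proof was simplified in [16]. Hilbert-space-valued kernels are treated in [2]. For general norms, the bounds of [5, 6] for Gaussian chaos and of [1] for $U$-statistics are in terms of strong parameters.

The closest work is [3, 4]. Those papers prove the lower bound in (1.3) and its higher-order analogue, and the upper bound for a class of spaces that includes the $L_q$ spaces. For general norms they prove (1.3) up to logarithmic factors, and an upper bound in all orders that has additional terms. Example 3.1 shows that these terms can be too large by a polynomial factor.

A complementary literature studies approximation in distribution. For incomplete $U$-statistics with $d=1$, the limit laws are given in [13]. In high dimensions, [10] gives sharp Gaussian approximations for sums, and [8] approximates maxima of canonical $U$-statistics of order two by Gaussian chaos. Our results describe the tails of such chaos limits, and also apply directly in finite samples.

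From a technical point of view, Lemma A.2 adapts Talagrand's Sudakov-type minoration for Gaussian chaos of order two [19]. Lemma A.3 is a multilinear version of the usual comparison of empirical and population variances by the contraction principle. The new step is the sample-splitting argument of Lemma A.4.

### 1.2. Organization

Section 2 defines the weak parameters, and Section 3 states the main inequalities. Section 4 applies them to complete and incomplete $U$-statistics. Section 5 discusses what remains open. All proofs are in Appendix A.

### 1.3. Notation

Throughout, $(F,|\cdot|)$ is a real separable Banach space and $T$ is the unit ball of its dual. The main example is $(\mathbb R^d,|\cdot|_\infty)$. We write $|\cdot|_2$ for the Euclidean norm of an array, $\|\xi\|_p=(\mathbb E|\xi|^p)^{1/p}$ and $[n]=\{1,\dots,n\}$. The constants in $\lesssim$ and $\asymp$ depend only on the order of the statistic, which is $k$ in Sections 2 and 3 and $r$ in Section 4.

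## 2. Weak parameters of decoupled $U$-statistics

Let $X^j_i$, $i\in[n]$, $j\in[k]$, be independent random variables, not necessarily identically distributed. Let $\varepsilon^j_i$ be independent random signs, independent of them. For $\mathbf i=(i_1,\dots,i_k)\in[n]^k$ and $I\subset[k]$, put
$$\mathbf i_I=(i_j)_{j\in I},\qquad X_{\mathbf i_I}=(X^j_{i_j})_{j\in I},\qquad \varepsilon_{\mathbf i_I}=\prod_{j\in I}\varepsilon^j_{i_j}.$$
Let $\mathbb E_I$ denote integration over $(X^j,\varepsilon^j)$, $j\in I$. Fix $p\ge2$ and $F$-valued kernels $h_{\mathbf i}$ with $\|h_{\mathbf i}(X_{\mathbf i})\|_p<\infty$. We call
$$V=\sum_{\mathbf i\in[n]^k}\varepsilon_{\mathbf i}\,h_{\mathbf i}(X_{\mathbf i})\tag{2.1}$$
a statistic of order $k$. A statistic of order zero is a constant vector. If the kernels are canonical, that is, centered in each argument, then by symmetrization removing the signs changes each quantity below by a factor of at most $2^k$.

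### 2.1. Contractions

For a nonempty $B\subset[k]$, let $\mathcal F_B$ be the set of families $f=(f_{\mathbf i_B})$ of real functions with $\sum_{\mathbf i_B}\mathbb Ef_{\mathbf i_B}(X_{\mathbf i_B})^2\le1$. The contraction of $V$ with $f\in\mathcal F_B$ is
$$V[f]=\sum_{\mathbf i}\varepsilon_{\mathbf i_{B^c}}\,\mathbb E_B\big[h_{\mathbf i}(X_{\mathbf i})f_{\mathbf i_B}(X_{\mathbf i_B})\big],$$
a statistic of order $k-|B|$.

Let $\mathcal P=\{B_1,\dots,B_s\}$ be a collection of disjoint nonempty subsets of $[k]$. It may be empty and need not cover $[k]$. Define
$$W_{\mathcal P}(V)=\sup_{f_a\in\mathcal F_{B_a}}\mathbb E\big|V[f_1]\cdots[f_s]\big|,\qquad \mathcal W_p(V)=\sum_{\mathcal P}p^{|\mathcal P|/2}\,W_{\mathcal P}(V).\tag{2.2}$$
Thus $W_\emptyset=\mathbb E|V|$, and
$$W_{\{[k]\}}^2=\sup_{u\in T}\sum_{\mathbf i}\mathbb E\,u(h_{\mathbf i}(X_{\mathbf i}))^2$$
is the weak variance. The test functions in (2.2) are chosen before the expectation is taken.

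### 2.2. Slices

For $I\subset[k]$, fixing the indices $\mathbf i_I$ gives the slice
$$V_{\mathbf i_I}=\sum_{\mathbf i_{I^c}}\varepsilon_{\mathbf i_{I^c}}h_{\mathbf i}(X_{\mathbf i}).$$
Put $M_I(V)=\max_{\mathbf i_I}|V_{\mathbf i_I}|$, so that $M_\emptyset=|V|$, and define the envelope term
$$\mathcal J_p(V)=\sum_{\emptyset\ne I\subset[k]}p^{|I|}\,\|M_I(V)\|_p.\tag{2.3}$$
For $k=1$ this is $p\|\max_i|h_i(X_i)|\|_p$, which corresponds to the last term in (1.2). In general it measures the influence of single observations.

## 3. Moment and tail bounds

The following is the main result of the paper.

**Theorem 3.1 (Moments of canonical $U$-statistics).** *For every statistic $V$ of order $k$ and every $p\ge2$,*
$$\|V\|_p\lesssim\mathcal W_p(V)+\mathcal J_p(V)\qquad\text{and}\qquad\mathcal W_p(V)\lesssim\|V\|_p+\mathcal J_p(V).\tag{3.1}$$

**Remark 3.1 (Comments on the envelope term).** An envelope term is needed already for $k=1$, because of Poisson tails. It can be expanded by applying the theorem to the slices. Using $M_I^p\le\sum_{\mathbf i_I}|V_{\mathbf i_I}|^p$ and induction on $k$, we obtain
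$$\mathbb E|V|^p\le C_k^p\sum_{I\subset[k]}\ \sum_{\mathcal P\text{ in }I^c}p^{\,p(|I|+|\mathcal P|/2)}\sum_{\mathbf i_I}\mathbb E\,W_{\mathcal P}(V_{\mathbf i_I})^p,$$
where $W_{\mathcal P}(V_{\mathbf i_I})$ is computed conditionally on $X_{\mathbf i_I}$. This extends the real-valued inequality of [1] to arbitrary norms.

Next, let $g^1,\dots,g^k$ be independent standard Gaussian vectors in $\mathbb R^n$, and let
$$G=\sum_{\mathbf i}a_{\mathbf i}\,g^1_{i_1}\cdots g^k_{i_k},\qquad a_{\mathbf i}\in F.$$
The weak parameters of $G$ are
$$W_{\mathcal P}(G)=\sup\Big\{\mathbb E\Big|\sum_{\mathbf i}a_{\mathbf i}\prod_{B\in\mathcal P}x^B_{\mathbf i_B}\prod_{j\notin\bigcup\mathcal P}g^j_{i_j}\Big|:\ |x^B|_2\le1\text{ for }B\in\mathcal P\Big\},$$
and $\mathcal W_p(G)$ is defined from them as in (2.2).

**Theorem 3.2 (Moments of Gaussian chaos).**

*(i) For every $p\ge2$,*
$$\|G\|_p\asymp\sum_{\mathcal P}p^{|\mathcal P|/2}\,W_{\mathcal P}(G).\tag{3.2}$$

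*(ii) For $2\le p\le q$, we have $\big\||G|-\mathbb E|G|\big\|_p\lesssim\sqrt{p/q}\;\mathcal W_q(G)$.*

*(iii) Along any sequence of nonzero chaoses of order $k$, with $n$ and $F$ allowed to vary, $|G|/\mathbb E|G|\to1$ in probability if and only if $W_{\mathcal P}(G)/\mathbb E|G|\to0$ for every $\mathcal P\ne\emptyset$.*

Part (i) is the conjecture of [4], and its case $k=2$ is (1.3). By the decoupling inequalities of [5], it also gives the moments of multiple Wiener–Itô integrals, including the Banach-space Hanson–Wright inequality conjectured in [3].

Taking $q$ to be a large multiple of $p$ in (ii) shows that, for every $\eta>0$,
$$\mathbb P\Big(\big||G|-\mathbb E|G|\big|>\eta\,\mathbb E|G|+C_{k,\eta}\sum_{\mathcal P\ne\emptyset}p^{|\mathcal P|/2}W_{\mathcal P}(G)\Big)\le e^{-p}.$$

**Remark 3.2 (The real-valued case).** Let $F=\mathbb R$, and suppose that $\mathcal P$ does not cover $[k]$. By the Cauchy–Schwarz inequality, $W_{\mathcal P}$ is at most the parameter of the partition obtained by adding the uncovered indices as one more block. Hence (3.2) reduces to a sum over partitions of $[k]$, which is Latała's theorem [14]. That theorem is not used in our proof.

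**Example 3.1 (Comparison with earlier bounds).** Let $F$ be the $n\times n$ matrices with the nuclear norm, and let $a_{ij}=e_ie_j^T$. Then (1.3) gives $\|G\|_p\asymp n+\sqrt{pn}+p\asymp n+p$. The additional term in [3, 4] is $\mathbb E|\sum a_{ij}g_{ij}|$ with independent standard Gaussian $g_{ij}$, and this is of order $n^{3/2}$.

## 4. Complete and incomplete $U$-statistics

We return to i.i.d. observations and assume $n\ge2r$.

### 4.1. Canonical kernels

Let $g:S^l\to F$, with $1\le l\le r$, be bounded, symmetric and canonical. Let $\lambda=(\lambda_1,\dots,\lambda_s)$ be a possibly empty list of positive integers with sum $|\lambda|\le l$, and write $s(\lambda)=s$. For $f_a\in L^2(P^{\lambda_a})$, define
$$g[f_1,\dots,f_s](x)=\int g(y_1,\dots,y_s,x)\prod_{a=1}^s f_a(y_a)\,dP^{\lambda_a}(y_a),\qquad x\in S^{l-|\lambda|}.$$
With the convention that a $U$-statistic of order zero equals its constant kernel, put
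$$w_\lambda(g)=\sup_{\|f_a\|_{L^2}\le1}\mathbb E\big|U_n(g[f_1,\dots,f_s])\big|,\qquad J_{n,p}(g)=\sum_{a=1}^l\Big(\frac pn\Big)^a\sup_{x\in S^a}\big\|U_n(g(x,\cdot))\big\|_{p+\log n}.$$

**Theorem 4.1 (Complete $U$-statistics).** *For every $p\ge2$,*
$$\|U_n(g)\|_p+J_{n,p}(g)\ \asymp\ \sum_{\lambda}p^{s(\lambda)/2}\,n^{-|\lambda|/2}\,w_\lambda(g)+J_{n,p}(g).$$

For $l=2$ and the max-norm, the sum is
$$\mathbb E|U_n(g)|_\infty+\sqrt{\frac pn}\,\sup_{\|f\|_{L^2}\le1}\mathbb E\Big|\frac1n\sum_{i=1}^ng[f](X_i)\Big|_\infty+\frac{\sqrt p}n\max_j\|g_j\|_{\rm HS}+\frac pn\max_j\|g_j\|_{\rm op},$$
where the last two norms are those of the integral operator with kernel $g_j$ on $L^2(P)$.

### 4.2. Randomized incomplete $U$-statistics

Let $h:S^r\to\mathbb R^d$ be symmetric with $|h-\theta|_\infty\le b$. Its Hoeffding projections are $\pi_lh=(\delta_{x_1}-P)\cdots(\delta_{x_l}-P)P^{r-l}h$, and
$$U_n(h)-\theta=\sum_{l=1}^r\binom rlU_n(\pi_lh).$$
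Let $k\in[r]$ be such that $\pi_lh=0$ for $1\le l<k$. The choice $k=1$ imposes no condition. Put $\sigma^2=\max_j\operatorname{Var}h_j(X_1,\dots,X_r)$ and $L=p+\log(dn)$, and define
$$\Phi(p)=\mathbb E|U'_{n,N}-\theta|_\infty+\sigma\sqrt{\frac pN}+\sum_{l=k}^r\sum_{\lambda\ne\emptyset}p^{s(\lambda)/2}\,n^{-|\lambda|/2}\,w_\lambda(\pi_lh),$$
$$\rho(p)=bp\Big\{\frac1N+\sqrt{\frac L{nN}}+\frac{L^{(k-1)/2}}{n^{(k+1)/2}}\Big\}.$$

**Theorem 4.2 (Incomplete $U$-statistics).** *For every $N\ge1$ and every $p\ge2$ with $L\le n$, in the max-norm,*
$$\|U'_{n,N}-\theta\|_p+\rho(p)\asymp\Phi(p)+\rho(p).$$

**Corollary 4.3 (Quantiles).** *There are constants $c,C>0$ depending only on $r$ such that, if $p\ge C$, $L\le n$ and $\rho(p)\le c\,\Phi(p)$, then*
$$\mathbb P\big(|U'_{n,N}-\theta|_\infty>C\,\Phi(p)\big)\le e^{-p}\le\mathbb P\big(|U'_{n,N}-\theta|_\infty\ge c\,\Phi(p)\big).$$

**Remark 4.1 (Comments on the budget).** Suppose that $b$ is bounded, and that $\sigma$ and $\max_j\|\pi_kh_j\|_{L^2}$ are bounded away from zero. Then $\Phi(p)\gtrsim\sqrt p\,(N^{-1/2}+n^{-k/2})$, with a constant depending on these bounds. Hence $\rho(p)\ll\Phi(p)$ whenever $p\ll N$ and $pL^{\max(k-1,1)}\ll n$. This allows $d$ to grow exponentially in a power of $n$, and it places no upper bound on $N$.

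The formula for $\Phi$ separates the two sources of error. Beyond its effect on the mean, randomization contributes only the sub-Gaussian term $\sigma\sqrt{p/N}$. Every term that grows faster than $\sqrt p$ comes from the data and does not depend on $N$.

## 5. Discussions

We have reduced the deviations of degenerate $U$-statistics and of Gaussian chaos, in any norm, to their expectation and to weak parameters. Three limitations remain. First, the results give quantiles up to constant factors, so they do not yield confidence rectangles with exact asymptotic coverage. Second, as in (1.2), the expectation itself is not evaluated. A geometric description of $\mathbb E|G|$ is a separate problem; see [19]. Third, we have not tracked the dependence of the constants on the order, which matters for subsampled ensemble methods.

## Appendix A. Proofs

### A.1. Preliminary lemmas

We use five known facts. In them, $\varepsilon$ is a vector of independent signs and all constants are absolute.

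**(F1)** If $\varphi$ is convex and $\Lambda$-Lipschitz for $|\cdot|_2$, then $\|\varphi(\varepsilon)-\mathbb E\varphi(\varepsilon)\|_q\lesssim\Lambda\sqrt q$ for $q\ge2$ [17].

**(F2)** For $a\in\mathbb R^n$ and $p\ge2$, we have $\sqrt p\,|a|_2\lesssim\|\langle a,\varepsilon\rangle\|_p+p|a|_\infty$. This follows from the two-sided moment estimate in [12].

**(F3)** If $a_1,\dots,a_M$ satisfy $|a_l-a_{l'}|_2\ge\delta$ for $l\ne l'$ and $|a_l|_\infty\le b$, then
$$\mathbb E\max_l\langle a_l,\varepsilon\rangle\gtrsim\min\big(\delta\sqrt{\log M},\ \delta^2/b\big).$$
This is Sudakov's minoration for Bernoulli processes [19].

**(F4)** If $\mathcal A\subset[-b,b]^n$ and $s\ge1$, then
$$\Big\|\sup_{a\in\mathcal A}\Big|\sum_i\varepsilon_ia_i^2\Big|\Big\|_s\le4b\,\Big\|\sup_{a\in\mathcal A}\Big|\sum_i\varepsilon_ia_i\Big|\Big\|_s.$$
This follows from [15, Theorem 4.12].

**(F5)** Let $\Psi\ge0$ be a function of independent variables, and let $\Psi_i\le\Psi$ not depend on the $i$-th of them. Then, for $p\ge2$ [7, Theorem 2],
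$$\|(\Psi-\mathbb E\Psi)_+\|_p\lesssim\sqrt p\,\Big\|\Big(\sum_i(\Psi-\Psi_i)^2\Big)^{1/2}\Big\|_p.$$
In particular, suppose that $\Psi-\Psi_i\le b$ for a possibly random $b$, and that $\sum_i(\Psi-\Psi_i)\le r\Psi$. The right side is then at most $(rp\|b\|_p\|\Psi\|_p)^{1/2}$, so
$$\|\Psi\|_p\le2\,\mathbb E\Psi+Crp\,\|b\|_p.\tag{A.1}$$

Each quantity in Theorem 3.1 is a seminorm of $(h_{\mathbf i})$ that is continuous in $L_p$. By approximation, we may therefore assume that the $X^j_i$ take finitely many values and that $F$ is finite dimensional. All suprema below are then attained, and no measurability questions arise.

Write
$$\mathcal N_p(V)=\|V\|_p+\mathcal J_p(V)=\sum_{I\subset[k]}p^{|I|}\|M_I(V)\|_p.$$
For a nonempty $B\subset[k]$, define the strong parameter
$$H_B(V)=\sup_{u\in T}\Big(\sum_{\mathbf i_B}u(V_{\mathbf i_B})^2\Big)^{1/2}=\sup_{|y|_2\le1}\Big|\sum_{\mathbf i_B}y_{\mathbf i_B}V_{\mathbf i_B}\Big|.$$

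We may also regard $V$ as a statistic $V^B$ of order $|B|$ in the variables indexed by $B$. Its values lie in the $L_p$ space of $F$-valued functions of the remaining variables. Since a maximum of norms is at most the norm of the maximum,
$$\|V^B\|_p=\|V\|_p,\qquad\mathcal J_p(V^B)\le\mathcal J_p(V),\qquad|V^B[f]|=\|V[f]\|_p\quad(f\in\mathcal F_B).\tag{A.2}$$

**Lemma A.1 (Contractions).** *If $f\in\mathcal F_B$, $j\in B$ and $I\subset B^c$, then*
$$\sqrt p\,\|M_I(V[f])\|_p\lesssim\|M_I(V)\|_p+p\,\|M_{I\cup\{j\}}(V)\|_p.$$
*Consequently $\sqrt p\,\mathcal N_p(V[f])\lesssim\mathcal N_p(V)$ and $\sqrt p\,\mathcal J_p(V[f])\lesssim\mathcal J_p(V)$.*

*Proof.* First let $B=[k]$ and $I=\emptyset$. Choose $u\in T$ with $u(V[f])=|V[f]|$. By the Cauchy–Schwarz inequality and the orthogonality of the signs,
$$|V[f]|^2\le\sum_{\mathbf i}\mathbb E\,u(h_{\mathbf i}(X_{\mathbf i}))^2=\mathbb E\sum_{i_j}u(V_{i_j})^2.$$
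Applying (F2) to the signs $\varepsilon^j$, with all other variables fixed, gives
$$\sqrt p\,\Big(\sum_{i_j}u(V_{i_j})^2\Big)^{1/2}\lesssim\big(\mathbb E_{\varepsilon^j}|V|^p\big)^{1/p}+p\,M_{\{j\}}(V).$$
Taking $L_p$ norms, which dominate $L_2$ norms, proves this case.

In general, regard the family $(V_{\mathbf i_I})_{\mathbf i_I}$ as a statistic in the variables indexed by $B$. Its values lie in the $L_p$ space of $\ell_\infty(F)$-valued functions of the remaining variables. The case just proved, applied to this statistic, gives the first claim. The other two follow on multiplying by $p^{|I|}$ and summing over $I$. ∎

**Lemma A.2 (Covering numbers).** *Let $V=\sum_{\mathbf i}\varepsilon_{\mathbf i}a_{\mathbf i}$ have constant kernels $a_{\mathbf i}\in F$, and let $2\le q\le p$. Then the set $\{(u(a_{\mathbf i}))_{\mathbf i}:u\in T\}$ can be covered by at most $e^q$ Euclidean balls of radius*
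$$C_k\Big(\frac{\mathbb E|V|}{\sqrt q}+\frac{\sqrt q}p\,\mathcal N_p(V)\Big).$$

*Proof.* For $u\in2T$, put $\varphi_u=(\sum_{i_k}u(V_{i_k})^2)^{1/2}$. This is a function of $\varepsilon^1,\dots,\varepsilon^{k-1}$, and $\|\varphi_u\|_2=|(u(a_{\mathbf i}))|_2$.

For $j<k$, the function $\varphi_u$ is convex in $\varepsilon^j$. Its Lipschitz constant $\Lambda_j$ is the operator norm of the matrix $(u(V_{i_j,i_k}))_{i_j,i_k}$. Fix the signs other than $\varepsilon^j$ and $\varepsilon^k$, and apply Lemma A.1 twice to the resulting real statistic of order two. Integrating over the fixed signs gives $p\|\Lambda_j\|_p\lesssim\mathcal N_p(V)$. By telescoping, Jensen's inequality and (F1),
$$\|\varphi_u-\mathbb E\varphi_u\|_q\le\sum_{j<k}\|\varphi_u-\mathbb E_{\{j\}}\varphi_u\|_q\lesssim\frac{\sqrt q}p\,\mathcal N_p(V).$$
Since $\big|\|\varphi_u\|_2-\mathbb E\varphi_u\big|\le\|\varphi_u-\mathbb E\varphi_u\|_2$, we obtain
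$$\big\|\varphi_u-|(u(a_{\mathbf i}))|_2\big\|_q\le\Delta,\qquad \Delta:=C\sqrt q\,\mathcal N_p(V)/p.\tag{A.3}$$
For $k=1$ the left side is zero.

Suppose that $u_1,\dots,u_M\in T$, with $M=\lfloor e^q\rfloor+1$, give arrays at mutual distances greater than $\delta$. By (A.3), Markov's inequality and a union bound,
$$\varphi_{u_l-u_{l'}}\ge\delta-e^4\Delta\quad\text{for all }l\ne l'$$
with probability at least $1-M^2e^{-4q}\ge0.9$. Each of the inequalities
$$\mathbb E_{\{k\}}|V|\le4\,\mathbb E|V|,\qquad M_{\{k\}}(V)\le4\,\mathcal N_p(V)/p$$
holds with probability at least $3/4$. Fix values of $\varepsilon^1,\dots,\varepsilon^{k-1}$ at which all three events occur. If $\delta>e^4\Delta$, then (F3) applied to the vectors $(u_l(V_{i_k}))_{i_k}$ gives
$$\delta-e^4\Delta\lesssim\frac{\mathbb E|V|}{\sqrt q}+\Big(\frac{\mathbb E|V|\,\mathcal N_p(V)}p\Big)^{1/2}\lesssim\frac{\mathbb E|V|}{\sqrt q}+\frac{\sqrt q}p\,\mathcal N_p(V).$$
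So when $\delta$ is the stated radius with $C_k$ large, a maximal $\delta$-separated set has at most $e^q$ points. Such a set provides the cover. ∎

**Lemma A.3 (Empirical variance).** *We have*
$$p\,\|H_{[k]}(V)\|_p^2\le p\,W_{\{[k]\}}(V)^2+8\,\|V\|_p\,\mathcal J_p(V).$$

*Proof.* For $0\le j\le k$, let
$$Q_j=\sup_{u\in T}\mathbb E_{[j]}\sum_{\mathbf i}u(h_{\mathbf i}(X_{\mathbf i}))^2,$$
so that $Q_0=H_{[k]}^2$ and $Q_k=W_{\{[k]\}}^2$. Fix $j\ge1$, and let $\mathbb E'$ integrate over $X^1,\dots,X^{j-1}$ and all the signs. Then $Q_{j-1}=\sup_u\mathbb E'\sum_{i_j}u(V_{i_j})^2$, and hence
$$Q_{j-1}\le Q_j+\mathbb E'\sup_{u\in T}\Big|\sum_{i_j}\big\{u(V_{i_j})^2-\mathbb E_{\{j\}}u(V_{i_j})^2\big\}\Big|.$$
Given all variables except $X^j$, the slices $V_{i_j}$ are independent. By Jensen's inequality, symmetrization with the signs $\varepsilon^j$, and (F4),
$$\|Q_{j-1}\|_{p/2}\le\|Q_j\|_{p/2}+8\,\big\|M_{\{j\}}(V)\,|V|\big\|_{p/2}\le\|Q_j\|_{p/2}+8\,\|M_{\{j\}}(V)\|_p\|V\|_p.$$
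Summing over $j$ proves the lemma. ∎

### A.2. Proof sketch of Theorem 3.1

The idea is clearest for (1.3). Write $|G|=\sup_{A\in\mathcal A}\langle g,Ag'\rangle$ for a set $\mathcal A$ of matrices. Gaussian concentration reduces the problem to bounding $\mathbb E\sup_A|Ag'|_2$. The obstacle is that the direction of $A^*g'$, where $A^*$ is the maximizer, depends on $g'$.

Write $g'=(\gamma'+\gamma'')/\sqrt2$ with independent standard Gaussian $\gamma',\gamma''$. The difference $\gamma'-\gamma''$ is independent of $A^*$. Hence $A^*\gamma'$ and $A^*\gamma''$ differ on average by at most $\sqrt2\sup_A|A|_2$, which is a weak parameter.

By Sudakov's minoration, the set $\{A\gamma':A\in\mathcal A\}$ is covered by $e^p$ balls whose radius is on average of order $\mathbb E|G|/\sqrt p$. So, up to these two errors, the length of $A^*\gamma''$ is attained along one of $e^p$ directions that depend on $\gamma'$ alone. These directions are independent of $\gamma''$, and a union bound moves the supremum over directions outside the expectation.

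For $U$-statistics, two random halves of the sample play the roles of $\gamma'$ and $\gamma''$.

### A.3. Proofs for Section 3

Put $\Psi=\mathbb E_{\varepsilon^k}|V|$, where only the signs $\varepsilon^k$ are integrated. We drop the argument $V$ when there is no ambiguity.

**Lemma A.4 (Sample splitting).** *Let $2\le q\le p$ and $k\in B\subset[k]$. Then*
$$\begin{aligned}\sqrt p\,\|H_B\|_p\lesssim{}&\sum_{B'\supsetneq B}\sqrt p\,\|H_{B'}\|_p+\sqrt{\frac pq}\,\|\Psi\|_p+\sqrt{\frac qp}\,\mathcal N_p\\&+\big(\|V\|_p\,\mathcal J_p\big)^{1/2}+\sqrt p\sup_{f\in\mathcal F_B}\|V[f]\|_p.\end{aligned}$$

*Proof.* For $B=[k]$ this follows from Lemma A.3. Assume that $B\ne[k]$, and put $\kappa=|B^c|$.

*Step 1: The two halves.* Let $\tau^j_i$, for $j\in B^c$ and $i\in[n]$, be new independent signs. Define $V'$ by replacing $\varepsilon^j_i$ in (2.1) with $\varepsilon^j_i(1+\tau^j_i)/2$ for every $j\in B^c$. Define $V''$ in the same way using $(1-\tau^j_i)/2$.

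Given $\tau$ and $X^B=(X^j)_{j\in B}$, the families $(V'_{\mathbf i_B})$ and $(V''_{\mathbf i_B})$ are independent, because they involve disjoint sets of variables. Moreover, for fixed $\tau$, each family is a conditional expectation of $(V_{\mathbf i_B})$, obtained by integrating out the signs in the other half.

Let $u^*$ attain the supremum in $H_B$. It does not depend on $\tau$. Put
$$a'=(u^*(V'_{\mathbf i_B}))_{\mathbf i_B},\qquad a''=(u^*(V''_{\mathbf i_B}))_{\mathbf i_B}.$$
Expanding the products of the factors $(1\pm\tau^j_i)/2$ gives
$$a'=2^{-\kappa}\sum_{K\subset B^c}a^K,\qquad a''=2^{-\kappa}\sum_{K\subset B^c}(-1)^{|K|}a^K,$$
where
$$a^K_{\mathbf i_B}=\sum_{\mathbf i_K}\tau_{\mathbf i_K}\,\varepsilon_{\mathbf i_K}\,u^*(V_{\mathbf i_{B\cup K}}).$$
We have $|a^\emptyset|_2=H_B$. For $K\ne\emptyset$, we have $\mathbb E_\tau a^K=0$ and $\mathbb E_\tau|a^K|_2^2\le H_{B\cup K}^2$. The term $a^\emptyset$ cancels in $a'-a''$. Therefore
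$$H_B\le2^\kappa\,\mathbb E_\tau|a''|_2,\qquad\mathbb E_\tau|a'-a''|_2\le\sum_{B'\supsetneq B}H_{B'}.\tag{A.4}$$

*Step 2: Directions from the first half.* Apply Lemma A.2 to $V'$, viewed as a chaos in the signs $(\varepsilon^j)_{j\in B}$ with coefficients $V'_{\mathbf i_B}$. We obtain at most $e^q$ centers and a radius $\delta$ such that $a'$ lies within $\delta$ of some center. The centers and the radius depend only on $(V'_{\mathbf i_B})$. By Jensen's inequality, the conditional expectation property in Step 1, and the assumption $k\in B$,
$$\|\delta\|_p\lesssim\frac{\|\Psi\|_p}{\sqrt q}+\frac{\sqrt q}p\,\mathcal N_p(V).\tag{A.5}$$

Let $\mathcal Y$ consist of the vectors $y=z/|z|_2$, where $z$ ranges over the centers and $0/0=0$. For such $y$ and $z$,
$$|a''|_2\le|z|_2+|a''-z|_2\le\langle y,a''\rangle+2|a''-z|_2.$$
Choosing the center closest to $a'$, we get
$$|a''|_2\le R+2\delta+2|a'-a''|_2,\qquad R:=\max_{y\in\mathcal Y}\Big|\sum_{\mathbf i_B}y_{\mathbf i_B}V''_{\mathbf i_B}\Big|.\tag{A.6}$$

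*Step 3: Evaluation on the second half.* Given $\tau$ and $X^B$, the set $\mathcal Y$ is independent of $(V''_{\mathbf i_B})$. Bounding the maximum by a sum and using Jensen's inequality,
$$\mathbb E\big[R^p\mid\tau,X^B\big]\le e^q\sup_{|y|_2\le1}\mathbb E_{B^c}\Big|\sum_{\mathbf i_B}y_{\mathbf i_B}V_{\mathbf i_B}\Big|^p=e^q\,H_B(V^B)^p.$$
Since $q\le p$, Lemma A.3 applied to $V^B$, together with (A.2), gives
$$\sqrt p\,\|R\|_p\lesssim\sqrt p\sup_{f\in\mathcal F_B}\|V[f]\|_p+\big(\|V\|_p\,\mathcal J_p(V)\big)^{1/2}.\tag{A.7}$$

Finally, apply $\mathbb E_\tau$ to (A.6), use (A.4), and take $L_p$ norms. The bounds (A.5) and (A.7) then yield the lemma. ∎

**Proof of Theorem 3.1.** Applying Lemma A.1 once for each block of $\mathcal P$ gives $p^{|\mathcal P|/2}W_{\mathcal P}\lesssim\mathcal N_p$. This is the second inequality in (3.1). We prove the first by induction on $k$, simultaneously for all spaces $F$. The case $k=0$ is trivial.

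*Step 1: The conditional mean.* Fix all variables except $X^k$ and $\varepsilon^k$. Let $\Psi_i$ be $\Psi$ computed without the slice $i_k=i$. By Jensen's inequality and the triangle inequality, $0\le\Psi-\Psi_i\le M_{\{k\}}$. The $n$ reduced sums add up to $(n-1)V$, so $(n-1)\Psi\le\sum_i\Psi_i$, that is, $\sum_i(\Psi-\Psi_i)\le\Psi$. Applying (A.1) and integrating over the fixed variables,
$$\|\Psi\|_p\lesssim\big\|\mathbb E_{\{k\}}|V|\big\|_p+\mathcal J_p.\tag{A.8}$$

*Step 2: Reduction of the order.* As a function of $\varepsilon^k$, $|V|$ is convex with Lipschitz constant $H_{\{k\}}$. By (F1),
$$\|V\|_p\le\|\Psi\|_p+C\sqrt p\,\|H_{\{k\}}\|_p.\tag{A.9}$$
Let $\eta\in(0,1]$, and suppose first that $q:=\eta p\ge2$. Apply Lemma A.4 to the sets $B\ni k$ in decreasing order of size, and substitute the result in (A.9). We obtain
$$\|V\|_p\le C_1\Big\{\frac{\|\Psi\|_p}{\sqrt\eta}+\sqrt\eta\,\big(\|V\|_p+\mathcal J_p\big)+\big(\|V\|_p\,\mathcal J_p\big)^{1/2}+\sum_{B\ni k}\sqrt p\sup_{f\in\mathcal F_B}\|V[f]\|_p\Big\},$$
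where $C_1\ge1$ depends only on $k$.

Take $\eta=(4C_1)^{-2}$ and use $C_1(\|V\|_p\mathcal J_p)^{1/2}\le\|V\|_p/4+C_1^2\mathcal J_p$. The terms in $\|V\|_p$ can then be absorbed on the left. With (A.8), this gives
$$\|V\|_p\lesssim\big\|\mathbb E_{\{k\}}|V|\big\|_p+\sum_{B\ni k}\sqrt p\sup_{f\in\mathcal F_B}\|V[f]\|_p+\mathcal J_p(V).\tag{A.10}$$
If instead $p<2/\eta$, Khintchine's inequality gives $H_{\{k\}}\lesssim\Psi$. In that case (A.10) follows directly from (A.8) and (A.9).

*Step 3: Induction.* The variable $\mathbb E_{\{k\}}|V|$ is the norm of a statistic of order $k-1$ with values in the $L_1$ space of $F$-valued functions of $(X^k,\varepsilon^k)$. The weak parameters of that statistic are the $W_{\mathcal P}(V)$ for which $\mathcal P$ does not involve $k$. Its envelope term is at most $\mathcal J_p(V)$. By the induction hypothesis, the first term in (A.10) is $\lesssim\mathcal W_p(V)+\mathcal J_p(V)$.

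For $f\in\mathcal F_B$, the statistic $V[f]$ has order less than $k$, and $W_{\mathcal P}(V[f])\le W_{\mathcal P\cup\{B\}}(V)$. By the induction hypothesis and Lemma A.1,
$$\sqrt p\,\|V[f]\|_p\lesssim\sqrt p\,\mathcal W_p(V[f])+\sqrt p\,\mathcal J_p(V[f])\lesssim\mathcal W_p(V)+\mathcal J_p(V).$$
This completes the induction. ∎

**Proof of Theorem 3.2.** (i) Replace each $g^j_i$ by $\xi^j_i=M^{-1/2}\sum_{l\le M}\varepsilon^j_{i,l}$. This gives a statistic $V_M$ of the form (2.1), indexed by $([n]\times[M])^k$, with constant kernels $M^{-k/2}a_{\mathbf i}$.

For $I\ne\emptyset$, $M_I(V_M)$ equals $M^{-|I|/2}$ times a maximum of $n^{|I|}$ norms of fixed polynomials in the $\xi^j_i$. The $\xi^j_i$ have moments bounded uniformly in $M$, so $\mathcal J_p(V_M)\to0$ as $M\to\infty$. The central limit theorem and uniform integrability give $\|V_M\|_p\to\|G\|_p$.

Summing a test array over the indices $l$ and multiplying by $M^{-|B|/2}$ maps the Euclidean unit ball onto the Euclidean unit ball. Hence $W_{\mathcal P}(V_M)$ is given by the formula for $W_{\mathcal P}(G)$ with $\xi$ in place of $g$. The expectations in that formula converge pointwise and are equicontinuous on a compact set. Therefore $W_{\mathcal P}(V_M)\to W_{\mathcal P}(G)$, and (3.2) follows from Theorem 3.1.

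(ii) Let $H_j$ be the Lipschitz constant of $|G|$ as a function of $g^j$. Telescoping and Gaussian concentration give
$$\big\||G|-\mathbb E|G|\big\|_p\lesssim\sqrt p\sum_j\|H_j\|_p.$$
Given the other vectors, there is $u\in T$ for which $u(G)$ is $N(0,H_j^2)$. Hence $\sqrt q\,\|H_j\|_q\lesssim\|G\|_q$. Now use $p\le q$ and part (i).

(iii) If all the ratios tend to zero, then (ii) gives $\limsup\big\||G|/\mathbb E|G|-1\big\|_2\lesssim q^{-1/2}$ for every fixed $q\ge2$. Conversely, suppose that $|G|/\mathbb E|G|\to1$ in probability. The Kahane–Khintchine inequality, applied in each factor, gives $\|G\|_p\lesssim p^{k/2}\,\mathbb E|G|$. So all powers of the ratio are uniformly integrable, and $\|G\|_p/\mathbb E|G|\to1$ for every $p$. By (i), $\limsup W_{\mathcal P}(G)/\mathbb E|G|\lesssim p^{-1/2}$ for every $\mathcal P\ne\emptyset$ and every $p\ge2$. ∎

### A.4. Proofs for Section 4

Put $m=\lfloor n/r\rfloor$. For a symmetric canonical kernel $g$ of order $l\le r$, let
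$$V_m(g)=m^{-l}\sum_{\mathbf i\in[m]^l}\varepsilon_{\mathbf i}\,g(X_{\mathbf i}),$$
where all the $X^j_i$ have law $P$. The next lemma is standard, and we include a proof for completeness.

**Lemma A.5 (Decoupling).** *For every $p\ge1$,*
$$\|U_n(g)\|_p\asymp\|V_m(g)\|_p,\qquad\|U_n(h)-\theta\|_p\asymp\sum_{l=1}^r\|U_n(\pi_lh)\|_p.$$

*Proof.* Let $D_1,\dots,D_l\subset[n]$ be disjoint blocks of size $m$, and let $\bar U$ be the average of $g(X_\iota)$ over $D_1\times\dots\times D_l$. Symmetrization in each block gives $\|\bar U\|_p\asymp\|V_m(g)\|_p$. Averaging $\bar U$ over permutations of the sample gives $U_n(g)$, so $\|U_n(g)\|_p\le\|\bar U\|_p$. Since $g$ is canonical, inclusion–exclusion gives
$$\sum_{K\subset[l]}(-1)^{l-|K|}\,\mathbb E\Big[U_n(g)\ \Big|\ X_i,\ i\in\bigcup_{j\in K}D_j\Big]=\binom nl^{-1}m^l\,\bar U.$$
This proves the reverse inequality.

For the second claim, one direction is the triangle inequality. For the other, replace each $X_i$ by an independent copy with probability $1-t$, independently over $i$. Given the original sample, the conditional mean of the new value of $U_n(h)-\theta$ is
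$$\sum_l\binom rl\,t^l\,U_n(\pi_lh).$$
Its $L_p$ norm is at most $\|U_n(h)-\theta\|_p$ for all $t\in[0,1]$. Interpolation at $r+1$ fixed points bounds each coefficient of this polynomial. ∎

**Proof of Theorem 4.1.** Apply Theorem 3.1 to $V_m(g)$. The map $f\mapsto m^{-|B|/2}\sum_{\mathbf i_B}f_{\mathbf i_B}$ sends $\mathcal F_B$ onto the unit ball of $L^2(P^{|B|})$. So if $\lambda$ lists the block sizes of $\mathcal P$, Lemma A.5 gives
$$W_{\mathcal P}(V_m(g))=m^{-|\lambda|/2}\sup_{\|f_a\|_{L^2}\le1}\mathbb E\big|V_m(g[f_1,\dots,f_s])\big|\asymp n^{-|\lambda|/2}\,w_\lambda(g).$$
The slices are $m^{-|I|}V_m(g(X_{\mathbf i_I},\cdot))$. The $L_p$ norm of the maximum of $m^{|I|}$ variables is at most $e^{|I|}$ times their largest $L_{p+\log n}$ norm. Together with Lemma A.5, this gives $\mathcal J_p(V_m(g))\lesssim J_{n,p}(g)$. ∎

**Proof of Theorem 4.2.** Replacing $h$ by $h-\theta$, we may assume that $\theta=0$. Write $U=U_n(h)$ and $U'=U'_{n,N}$. Since $U=\mathbb E[U'\mid X_1,\dots,X_n]$, for every $s\ge1$ we have
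$$\|U\|_s\le\|U'\|_s,\qquad\|U'-U\|_s\le2\|U'\|_s.\tag{A.11}$$

*Step 1: The complete statistic.* A real Rademacher chaos of order $j$ has $L_L$ norm at most $L^{j/2}$ times its $L_2$ norm. Since $d^{1/L}\le e$, Lemma A.5 gives
$$\|U_n(\pi_lh(x,\cdot))\|_L\lesssim b\,(L/n)^{(l-a)/2}\qquad(x\in S^a).$$
Because $p\le L\le n$, it follows that for $l\ge k$,
$$J_{n,p}(\pi_lh)\lesssim b\,(p/n)(L/n)^{(k-1)/2}\le\rho(p).$$
Theorem 4.1 and Lemma A.5 now give
$$\|U\|_p+\rho(p)\asymp\mathbb E|U|_\infty+\sum_{l=k}^r\sum_{\lambda\ne\emptyset}p^{s(\lambda)/2}n^{-|\lambda|/2}w_\lambda(\pi_lh)+\rho(p).\tag{A.12}$$

*Step 2: Upper bound for the sampling error.* Let
$$\Psi=\mathbb E\Big[\Big|\frac1N\sum_{l=1}^N\varepsilon_lh(X_{\iota_l})\Big|_\infty\ \Big|\ X_1,\dots,X_n\Big],\qquad\hat\sigma^2=\max_jU_n(h_j^2).$$
Apply symmetrization and the order-one case of Theorem 3.1 conditionally on the data. This gives
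$$\|U'-U\|_p\lesssim\|\Psi\|_p+\sqrt{p/N}\,\|\hat\sigma\|_p+bp/N.$$
Each $U_n(h_j^2)$ is an average, over permutations, of means of $m$ i.i.d. variables in $[0,b^2]$ with expectation at most $\sigma^2$. Bernstein's inequality gives $\|U_n(h_j^2)\|_L\lesssim\sigma^2+b^2L/n$. Hence $\|\hat\sigma\|_p\lesssim\sigma+b\sqrt{L/n}$.

Let $\Psi_i$ be $\Psi$ computed without the terms for which $i\in\iota_l$. Each term is kept in exactly $n-r$ of the reduced sums, so $\sum_i(\Psi-\Psi_i)\le r\Psi$. The expected number of terms removed is $Nr/n$. The sub-Gaussian maximal inequality therefore gives
$$0\le\Psi-\Psi_i\le b\sqrt{2r\log(2d)/(nN)}.$$
By (A.1), $\|\Psi\|_p\lesssim\mathbb E\Psi+bp\sqrt{L/(nN)}$. Writing $h=(h-U)+U$ and desymmetrizing, we also have
$$\mathbb E\Psi\le2\,\mathbb E|U'-U|_\infty+\mathbb E|U|_\infty\lesssim\mathbb E|U'|_\infty.$$
Thus
$$\|U'-U\|_p\lesssim\mathbb E|U'|_\infty+\sigma\sqrt{p/N}+\rho(p).\tag{A.13}$$

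*Step 3: Lower bound for the sampling error.* Choose $j$ with $\operatorname{Var}h_j=\sigma^2$, and let $v^2=U_n(h_j^2)-U_j^2$. Hoeffding's bound $\operatorname{Var}U_j\le(r/n)\sigma^2$ gives $\mathbb Ev^2\ge\sigma^2/2$. Apply the second inequality in (3.1), in order one and conditionally on the data, to $N^{-1}\sum_l\varepsilon_l\{h_j(X_{\iota_l})-U_j\}$. Desymmetrizing and taking $L_p$ norms yields
$$\sigma\sqrt{p/N}\lesssim\sqrt{p/N}\,\|v\|_p\lesssim\|U'-U\|_p+bp/N.\tag{A.14}$$

The theorem follows from (A.11)–(A.14). ∎

**Proof of Corollary 4.3.** Let $Z=|U'_{n,N}-\theta|_\infty$, and assume $\Phi(p)>0$, since otherwise the claim is trivial. The first inequality follows from Theorem 4.2 and Markov's inequality.

For the second, Theorem 4.2 provides constants $c_1,C_1$ with
$$c_1\Phi(s)-\rho(s)\le\|Z\|_s\le C_1\big(\Phi(s)+\rho(s)\big)\qquad(2\le s\le p).$$
The function $\rho$ is increasing, and $\Phi(As)\le A^{r/2}\Phi(s)$ for $A\ge1$. Let $A\ge2$ and $s=p/A\ge2$, and suppose that $\rho(p)\le\tfrac12c_1A^{-r/2}\Phi(p)$. Then $\rho(2s)\le c_1\Phi(s)/2$. Hence $\|Z\|_s\ge c_1\Phi(s)/2$ and $\|Z\|_{2s}\le C_2\|Z\|_s$, where $C_2$ depends only on $r$.

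The Paley–Zygmund inequality gives
$$\mathbb P\big(Z\ge\|Z\|_s/2\big)\ge(1-2^{-s})^2\,C_2^{-2s}\ge e^{-A_0s},$$
where $A_0$ depends only on $r$. Take $A=\max(A_0,2)$. Then $e^{-A_0s}\ge e^{-p}$ and $\|Z\|_s/2\ge c_1A^{-r/2}\Phi(p)/4$, which proves the claim. ∎
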